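\documentclass[12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\om}{\omega}
\newcommand{\HH}{\mathscr H}
\newcommand{\HS}{\mathscr S}
\newcommand{\cA}{\mathscr A}
\newcommand{\kk}{\mathbf k}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{\bf Geometric quantization and Zimmer's problem\\ for symplectic actions of arithmetic groups}
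\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We use the parallel transport between the quantum spaces of different almost complex structures to study symplectic actions of irreducible higher rank lattices on compact manifolds with rational symplectic class. We show that the linear representation attached to such an action by cocycle superrigidity is either trivial, or nontrivial on every simple factor. It follows that for $d\geq3$ and $\ell$ prime, all such actions of $\SL_d(\Z[1/\ell])$ have finite image, in every dimension. It also follows that for a number field $K$, the least dimension of an infinite action of $\SL_d(\mathcal O_K)$ is $2d[K:\Q]$. Both statements fail for volume preserving actions.
\end{abstract}

\section{Introduction}

Geometric quantization replaces a compact symplectic manifold $(X,\om)$ of dimension $2n$ by a sequence of finite dimensional Hilbert spaces. It starts from a Hermitian line bundle $L$ with a Hermitian connection of curvature $R^L$ such that
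\begin{equation}\label{preq}
\om=\frac{\sqrt{-1}}{2\pi}R^L .
\end{equation}
Such a bundle exists after rescaling $\om$ when $(X,\om)$ is \emph{rational}, which means that $[\om]$ is proportional to a rational class. A compatible almost complex structure $J$ then selects a space $\HH_p^J$ of sections of $L^p$ for each large integer $p$. Ioos showed in \cite{Ioo18} that the parallel transport from $\HH_p^J$ to $\HH_p^{J'}$ along a path of almost complex structures is a Toeplitz operator, and computed its symbol. Thus the two spaces are related by a unitary operator which asymptotically commutes with multiplication by functions.

In this paper, we apply this fact to a basic problem of the Zimmer program \cite{Zim87}: to find the least dimension in which a given arithmetic group acts with infinite image while preserving a given type of geometric structure, here a symplectic form. Throughout, $X$ is compact, connected and without boundary, and actions are by smooth diffeomorphisms.

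Let $G$ be a finite product of groups, called its \emph{factors}, each of which is the group of points of a simply connected, absolutely almost simple algebraic group of rank at least $2$ over a local field of characteristic $0$. Let $\Gamma\subset G$ be an \emph{irreducible} lattice, so that its projection to every proper subproduct is dense. If $\Gamma$ acts symplectically on $X$, Zimmer's cocycle superrigidity theorem gives a countable partition of $X$ into invariant measurable sets $Y$. Over each of them, there is a measurable symplectic framing of $TX$ in which
\begin{equation}\label{super}
d\gamma_x=\rho_Y(\gamma)\,c(\gamma,x).
\end{equation}
Here $\rho_Y:G\to\Sp_{2n}(\R)$ is a continuous homomorphism, and $c$ takes values in a compact subgroup commuting with $\rho_Y(G)$. We discard the sets $Y$ of volume zero. Our main result, which follows from Theorem \ref{rigid}, restricts the homomorphisms that can occur.

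\begin{theorem}\label{main}
Let $\Gamma\subset G$ act symplectically on a compact rational symplectic manifold. Then each $\rho_Y$ is either trivial, or nontrivial on every factor of $G$.
\end{theorem}

This fails for volume preserving actions. Indeed, suppose that $G$ has several factors, let $G_1$ be an archimedean one and let $\Lambda\subset G_1$ be a cocompact lattice. Then $\Gamma$ acts on $G_1/\Lambda$, with derivative given by the adjoint representation of $G_1$. The diagonal action on $(G_1/\Lambda)^2$ even preserves a nondegenerate $2$-form, obtained by pairing the two tangent spaces with the Killing form. Theorem \ref{main} therefore depends on the equation $d\om=0$, which enters our proof through the line bundle $L$.

Write $s(G)$ for the least dimension of a continuous real symplectic representation of $G$ which is nontrivial on every factor. If $G$ has a non-archimedean factor, there is no such representation and we set $s(G)=+\infty$.

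\begin{theorem}\label{bound}
Let $\Gamma\subset G$ act symplectically on a compact rational symplectic manifold $X$ with $\dim X<s(G)$. Then $\Gamma$ preserves a measurable Riemannian metric. If $\Gamma$ is not cocompact, the action has finite image.
\end{theorem}

For the special linear and symplectic groups, this bound is attained. We thus get the following complete answer to the problem above for rational symplectic manifolds.

\begin{theorem}\label{arith}
Let $K$ be a number field, let $S$ be a finite set of places containing the archimedean ones, and let $\mathcal O_S$ be the ring of $S$-integers. Let $\Gamma$ be a subgroup of finite index in $\SL_d(\mathcal O_S)$ with $d\geq3$, or in $\Sp_{2d}(\mathcal O_S)$ with $d\geq2$.
\begin{enumerate}
\item If $S$ contains a finite place, every symplectic action of $\Gamma$ on a compact rational symplectic manifold, of any dimension, has finite image.
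\item Otherwise, the least dimension of a compact rational symplectic manifold on which $\Gamma$ acts symplectically with infinite image is $2d\,[K:\Q]$.
\end{enumerate}
\end{theorem}

Zimmer's conjecture predicts rigidity of volume preserving actions below the least dimension of a nontrivial representation of $G$. Brown, Fisher and Hurtado proved the first general cases in \cite{BFH22,BFH20}, and An, Brown and Zhang treated many non-split groups in \cite{ABZ24}. For $p$-adic and $S$-arithmetic groups, see also \cite{GC26}. The recent preprint \cite{Pre26} proves the volume preserving conjecture in general, and treats purely non-archimedean $G$ in all dimensions, by using property (T) to produce smooth invariant metrics.

The threshold in Zimmer's conjecture only sees the smallest factor of $G$, and it is pointed out in \cite[\S\,1.1]{BFH22} that it need not be sharp for a particular lattice. In fact, every group in Theorem \ref{arith} acts with infinite image on a compact quotient of $\SL_d(\C)$ or $\Sp_{2d}(\C)$, preserving a volume. No theorem valid for all volume preserving actions can therefore give a bound which grows indefinitely with $K$ or $S$.

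On the symplectic side, Polterovich showed in \cite{Pol02} that Hamiltonian actions of irreducible non-cocompact lattices of higher rank have finite image when $\pi_2(X)=0$, and Franks and Handel studied surfaces in \cite{FH06}. Theorem \ref{arith} makes no assumption on the homotopy groups of $X$, nor on the isotopy classes of the maps. The closest work in method is that of Charles and Polterovich \cite{CP22}, who first used quantization to obstruct Hamiltonian actions of finitely presented groups, by means of asymptotic unitary representations.

Our proof is a quantum version of the classical observation, due to Delzant \cite{Del95}, that a noncompact simple Lie group has no nontrivial symplectic action on a compact manifold, because the moment map would have bounded invariant image. Suppose that $G=G_1\times G_2$ and that $\rho_Y$ is trivial on $G_2$. Then \eqref{super} gives a family of measurable complex structures parametrized by $G_1$. Property (T) for $G_2$ makes their quantum spaces exactly equivariant, and this produces unitary representations of $G_1$ although $G_1$ is not known to act on $X$. Their spectral measures play the role of a moment map, and the parallel transport of \cite{Ioo18} shows that these measures cannot escape to infinity. The analytic input comes from \cite{Ioo18} and from the theory of Bergman kernels of Ma and Marinescu \cite{MM08}.

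The method has two limitations. It needs the action to lift exactly to a line bundle, so we do not treat irrational symplectic classes. It also gives nothing new when $G$ has a single factor, as is the case for $\SL_d(\Z)$.

Section \ref{bergsec} constructs approximate Bergman projections for measurable complex structures. Section \ref{quantsec} carries out the argument just described. Section \ref{applisec} deduces Theorems \ref{main}, \ref{bound} and \ref{arith}.

\section{Bergman projections and parallel transport}\label{bergsec}

We fix notation in Section \ref{setting} and recall the results we need on quantum spaces in Section \ref{transport}. In Section \ref{meas}, we extend their consequences to measurable complex structures.

\subsection{Setting}\label{setting}

Let $L$ satisfy \eqref{preq}, and set $dv=\om^n/n!$. Let $\HS_p$ be the Hilbert space of Hilbert--Schmidt operators on $L^2(X,L^p)$, with the normalized product and norm
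\[
\langle A,B\rangle_p=p^{-n}\Tr[B^*A],\qquad |A|_p=\langle A,A\rangle_p^{1/2}.
\]
For $A\in\HS_p$ with Schwartz kernel $A(x,y)$, define $\kk(A)\in L^2(X\times X)$ by $\kk(A)(x,y)=p^{-n/2}|A(x,y)|$. Then
\begin{equation}\label{lip}
\|\kk(A)-\kk(B)\|_{L^2}\leq|A-B|_p .
\end{equation}
Bounded functions on $X$ are identified with multiplication operators.

\begin{nota}
For sequences $A_p,B_p\in\HS_p$, we write $A_p\simeq B_p$ if $|A_p-B_p|_p\to0$ as $p\to+\infty$. This relation is preserved by adjoints, and by multiplication on either side by a sequence bounded in operator norm.
\end{nota}

We call a symplectic map $\varphi$ \emph{quantizable} if it lifts to $L$ preserving metric and connection. The lift is unique up to a constant phase. Conjugation by the lift thus defines a unitary action $A\mapsto\varphi\cdot A$ of the group of quantizable maps on $\HS_p$. Writing $\varphi\cdot f=f\circ\varphi^{-1}$ for functions, we have
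\begin{equation}\label{equiv}
\varphi\cdot(fA)=(\varphi\cdot f)(\varphi\cdot A),\qquad \kk(\varphi\cdot A)=\varphi\cdot\kk(A),
\end{equation}
where $\varphi$ acts diagonally on $X\times X$.

\subsection{Parallel transport}\label{transport}

Let $J$ be a smooth compatible almost complex structure, and set $|Z|_J^2=\om(Z,JZ)$. Following Guillemin and Uribe \cite{GU88}, consider the associated Bochner Laplacian on $L^p$, shifted by $-2\pi np$. Its spectrum lies in $[-C,C]\cup[4\pi p-C,+\infty[$ for some $C>0$, and $\HH^J_p$ is the sum of the eigenspaces of the first interval. Let $P_p^J$ be the orthogonal projection on $\HH_p^J$. The construction is natural, so that $\varphi\cdot P^J_p=P_p^{\varphi_*J}$ for $\varphi$ quantizable and $p$ large.

Let $\exp$ be the exponential map of a fixed Riemannian metric with volume form $dv$. The next result is from \cite{MM08}, in the form recalled in \cite[Prop.\,2.4,\,2.7]{Ioo18}.

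\begin{theorem}\label{berg}
Outside any neighborhood of the diagonal, $|P_p^J(x,y)|=O(p^{-\infty})$ uniformly. Uniformly for $x\in X$ and $Z\in T_xX$ bounded, we have
\[
\lim_{p\to+\infty}p^{-n}\big|P^J_p\big(x,\exp_x(Z/\sqrt p)\big)\big|=e^{-\frac\pi2|Z|_J^2}.
\]
\end{theorem}

For two compatible complex structures on a symplectic vector space, set
\begin{equation}\label{mdef}
m(J,J')=\det\Big(\frac{\mathrm{Id}-JJ'}2\Big)^{-1/2}=\int e^{-\frac\pi2(|Z|_J^2+|Z|_{J'}^2)}\,dZ,
\end{equation}
where $dZ$ is the Liouville measure. By the Cauchy--Schwarz inequality, $0<m(J,J')\leq1$, with equality only if $J=J'$. For almost complex structures on $X$, this defines a function on $X$. The following theorem is \cite[Th.\,3.16]{Ioo18} for the $L^2$-connection, together with the formula for $|\mu|$ given in \cite[Lem.\,3.1,\,Prop.\,3.2]{Ioo18}.

\begin{theorem}[Ioos]\label{ioos}
Let $\mathcal T_p:\HH_p^J\to\HH_p^{J'}$ be the unitary parallel transport along a smooth path of compatible almost complex structures from $J$ to $J'$. There is a smooth function $\mu$ with $|\mu|^{-2}=m(J,J')$ such that
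\[
\mathcal T_p=P_p^{J'}\mu\,P_p^J+O(p^{-1})
\]
in operator norm.
\end{theorem}

\begin{lem}\label{smooth}
For $J,J'$ smooth and $f\in L^\infty(X)$, we have
\[
|fP_p^J|_p\to\|f\|_{L^2},\qquad fP_p^J\simeq P_p^Jf,\qquad P_p^JP_p^{J'}P_p^J\simeq m(J,J')P_p^J .
\]
\end{lem}

\begin{proof}
Write $P=P_p^J$ and $P'=P_p^{J'}$. By Theorem \ref{berg},
\[
p^{-n}\int_X|P(x,y)|^2dv(y)=p^{-n}P(x,x)\longrightarrow1
\]
uniformly in $x$. This gives the first claim, and also $|Pf|_p\to\|f\|_{L^2}$. Next,
\[
|fP-Pf|_p^2=p^{-n}\iint|f(x)-f(y)|^2\,|P(x,y)|^2\,dv(x)\,dv(y).
\]
This tends to $0$ for continuous $f$ by the decay away from the diagonal, and then for bounded $f$ by approximation in $L^2$.

Finally, Theorem \ref{ioos} and the unitarity of $\mathcal T_p$ show that $P-P\bar\mu P'\mu P$ has operator norm $O(p^{-1})$. Its rank is $O(p^n)$, so that
$P\simeq P\bar\mu P'\mu P\simeq|\mu|^2PP'P$.
\end{proof}

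\subsection{Measurable complex structures}\label{meas}

Fix a measurable set $Y\subset X$. A \emph{measurable complex structure} over $Y$ is a measurable field of compatible complex structures on $TX|_Y$. No boundedness is assumed.

\begin{prop}\label{Q}
To each measurable complex structure $J$ over $Y$, one can attach a sequence $Q_p^J\in\HS_p$ so that the following holds for all $J,J'$ and all $f\in L^\infty(X)$.
\begin{enumerate}
\item[(i)] $0\leq Q_p^J\leq1$, $\ Q_p^J=1_YQ_p^J1_Y$ and $(Q_p^J)^2\simeq Q_p^J$.
\item[(ii)] $fQ_p^J\simeq Q_p^Jf$ and $|fQ_p^J|_p\to\|f\|_{L^2(Y)}$.
\item[(iii)] $Q_p^JQ_p^{J'}Q_p^J\simeq m(J,J')\,Q_p^J$.
\item[(iv)] Both $|Q_p^J-Q_p^{J'}|_p^2$ and $\|\kk(Q_p^J)-\kk(Q_p^{J'})\|^2_{L^2}$ tend to $2\int_Y(1-m(J,J'))\,dv$.
\item[(v)] $\varphi\cdot Q_p^J\simeq Q_p^{\varphi_*J}$ for every quantizable map $\varphi$ preserving $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
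Suppose first that $J$ and $J'$ are smooth on $X$, and set $Q_p^J=1_YP_p^J1_Y\simeq1_YP_p^J$. Then (i), (ii) and (iii) follow from Lemma \ref{smooth}, and (v) from naturality. With $Q=Q_p^J$ and $Q'=Q_p^{J'}$, we get
\[
\langle Q',Q\rangle_p=\langle Q',Q^3\rangle_p+o(1)=\langle QQ'Q,Q\rangle_p+o(1)\longrightarrow\int_Ym(J,J')\,dv .
\]
This gives the first limit in (iv). By \eqref{lip}, it also gives the upper bound for the second one. For the lower bound, replace $Q_p^J$ by $1_YP_p^J$ and substitute $y=\exp_x(Z/\sqrt p)$. Theorem \ref{berg} and Fatou's lemma yield
\[
\liminf_p\|\kk(Q)-\kk(Q')\|_{L^2}^2\geq\int_Y\int_{T_xX}\Big(e^{-\frac\pi2|Z|_J^2}-e^{-\frac\pi2|Z|_{J'}^2}\Big)^2dZ\,dv(x),
\]
and the right hand side is $2\int_Y(1-m(J,J'))\,dv$ by \eqref{mdef}.

Now let $J$ be measurable. The bundle of compatible complex structures is diffeomorphic to a vector bundle over $X$, so there are smooth $J_j$ converging to $J$ almost everywhere on $Y$. By (iv) and dominated convergence, the sequences $(Q_p^{J_j})_p$ are Cauchy in $j$ for the pseudo-distance $\limsup_p|A_p-B_p|_p$. If $j(p)\to+\infty$ slowly enough, they converge to $Q_p^J:=Q_p^{J_{j(p)}}$. Up to $\simeq$, this limit does not depend on the approximation, since two approximations can be interleaved. This gives (v). The other properties pass to the limit by \eqref{lip} and dominated convergence, because all the operators $Q_p^{J_j}$ have norm at most $1$.
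\end{proof}

\section{Quantization of lattice actions}\label{quantsec}

Section \ref{contsec} contains the consequence of property (T) that we use. In Section \ref{bundlesec}, we apply it to make the quantum spaces exactly equivariant. We bound the resulting quantum moment map in Section \ref{momentsec}, and conclude in Section \ref{rigidsec}.

In this whole section, $G_1$ is a connected semisimple Lie group whose simple factors have real rank at least $2$, and $G_2$ is a second countable locally compact group with property (T). We fix a lattice $\Gamma\subset G_1\times G_2$ with dense projection to $G_1$, and write $\gamma_1$ for the projection of an element $\gamma$.

\subsection{Continuous vectors}\label{contsec}

\begin{defi}
A vector $\xi$ in a unitary representation of $\Gamma$ is \emph{continuous} if $\gamma\cdot\xi\to\xi$ along every sequence in $\Gamma$ with $\gamma_1\to e$.
\end{defi}

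The continuous vectors form a closed invariant subspace. On it, the action of $\Gamma$ extends by uniform continuity to a strongly continuous unitary representation of $G_1$, written $g\cdot\xi$. A continuous $\Gamma$-equivariant map, linear or not, sends continuous vectors to continuous vectors.

The link between continuous vectors and induced representations is classical, see \cite{Mar91,Sha00}. We need the following asymptotic form.

\begin{lem}\label{T}
For each $p$, let $\xi_p$ be a vector in a unitary representation of $\Gamma$, with $\sup_p\|\xi_p\|<+\infty$. Assume that $\limsup_p\|\gamma\cdot\xi_p-\xi_p\|\to0$ as $\gamma_1\to e$. Let $\xi_p'$ be the orthogonal projection of $\xi_p$ on the continuous vectors. Then
\[
\lim_p\|\xi_p-\xi'_p\|=0\qquad\text{and}\qquad\lim_{g\to e}\,\limsup_p\|g\cdot\xi_p'-\xi_p'\|=0 .
\]
\end{lem}

\begin{proof}
Fix $\delta>0$. Choose a symmetric open neighborhood $U$ of $e$ in $G_1$ such that $\limsup_p\|\gamma\cdot\xi_p-\xi_p\|\leq\delta$ whenever $\gamma_1\in U^3$. By density, every orbit of $\Gamma$ acting on $G_1\times G_2$ from the left meets $U\times G_2$. We can thus choose a Borel fundamental domain $D\subset U\times G_2$, and we normalize the Haar measure by $|D|=1$.

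The induced representation consists of the maps $F$ on $G_1\times G_2$ with $F(\gamma h)=\gamma\cdot F(h)$ which are square integrable over $D$. The group acts by right translations. Let $F_p$ be the element equal to $\xi_p$ on $D$. Then
\[
\|h\cdot F_p-F_p\|^2=\sum_{\gamma\in\Gamma}w_h(\gamma)\,\|\gamma\cdot\xi_p-\xi_p\|^2,\qquad w_h(\gamma)=|Dh\cap\gamma D| .
\]
The probability vector $w_h\in\ell^1(\Gamma)$ depends continuously on $h$. For $h\in U\times G_2$, it is supported on the elements with $\gamma_1\in U^3$. Hence for every compact set $B\subset U\times G_2$,
\begin{equation}\label{almost}
\limsup_p\,\sup_{h\in B}\|h\cdot F_p-F_p\|\leq\delta .
\end{equation}

By property (T), there are $G_2$-invariant vectors $F_p'$ with $\limsup_p\|F'_p-F_p\|\leq C\delta$, where $C$ depends only on $G_2$. After convolution with an approximate unit of $G_1$, we may assume that $F_p'$ is a continuous function of the $G_1$-variable. Then $\zeta_p=F'_p(e)$ is a continuous vector, and $F'_p(h)=h_1\cdot\zeta_p$ by density. For $g\in U$, we deduce from \eqref{almost} that
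\[
\limsup_p\|g\cdot\zeta_p-\zeta_p\|=\limsup_p\|g\cdot F_p'-F_p'\|\leq(1+2C)\delta .
\]
Moreover,
\[
\|\xi_p-\zeta_p\|\leq\|F_p-F'_p\|+\Big(\int_D\|h_1\cdot\zeta_p-\zeta_p\|^2dh\Big)^{1/2}.
\]
The integrand is bounded, so Fatou's lemma gives $\limsup_p\|\xi_p-\zeta_p\|\leq(1+3C)\delta$. Both $\|\xi_p-\xi_p'\|$ and $\|\zeta_p-\xi'_p\|$ are at most $\|\xi_p-\zeta_p\|$. As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Equivariant quantum spaces}\label{bundlesec}

Let $\Gamma$ act on $(X,\om)$ by quantizable maps. For the rest of Section \ref{quantsec}, we fix an invariant measurable set $Y$ of positive volume and a measurable complex structure $J$ over $Y$. We assume that there is a continuous function $m:G_1\to\,]0,1]$ such that for every $\gamma\in\Gamma$,
\begin{equation}\label{hyp}
m(J,\gamma_*J)=m(\gamma_1)\quad\text{almost everywhere on }Y .
\end{equation}
Let $\cA_p\subset\HS_p$ be the space of continuous vectors. The universal cover $\widetilde G_1$ acts on continuous vectors through $G_1$.

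\begin{lem}\label{inner}
The space $\cA_p$ is stable under products and adjoints. There is a strongly continuous unitary representation $\sigma_p$ of $\widetilde G_1$ on $L^2(X,L^p)$ such that
\[
g\cdot A=\sigma_p(g)\,A\,\sigma_p(g)^{-1}\qquad\text{for all }g\in\widetilde G_1,\ A\in\cA_p .
\]
\end{lem}

\begin{proof}
The product and the adjoint are continuous and equivariant on $\HS_p$, which gives the first claim. On $\cA_p$, each $g\in G_1$ is a pointwise limit of unitary conjugations for the Hilbert--Schmidt norm. It therefore acts by a $*$-automorphism preserving the operator norm. We get an action of $G_1$ on the operator norm closure $\overline{\cA_p}$, with norm continuous orbits.

Now $\overline{\cA_p}$ is a $C^*$-algebra of compact operators. By \cite[\S\,1.4]{Arv76}, there is an orthogonal decomposition
\[
L^2(X,L^p)=H_0\oplus\bigoplus_{i\geq1}H_i\otimes\C^{k_i}
\]
in which $\overline{\cA_p}$ vanishes on $H_0$ and is the direct sum of the ideals $\mathcal K(H_i)\otimes\mathrm{Id}$, where $\mathcal K$ denotes the compact operators. Automorphisms permute these ideals, and nonzero projections in different ideals are at distance $1$. As $G_1$ is connected, it preserves each ideal.

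Every automorphism of $\mathcal K(H_i)$ is a unitary conjugation, so we get a continuous projective representation of $G_1$ on $H_i$. By Bargmann's theorem \cite{Bar54}, a continuous projective unitary representation of a simply connected semisimple Lie group lifts to a unitary representation. We take for $\sigma_p$ the direct sum of these lifts, acting trivially on $H_0$ and on the spaces $\C^{k_i}$.
\end{proof}

\begin{prop}\label{Pi}
There are operators $\Pi_p\in\cA_p$ with $0\leq\Pi_p\leq1$, $\,\Pi_p=1_Y\Pi_p1_Y$ and $\Pi_p\simeq Q_p^J$. Writing $\Pi_p^g=g\cdot\Pi_p$, they satisfy
\begin{equation}\label{eps}
\varepsilon(g):=\limsup_p|\Pi_p^g-\Pi_p|_p\longrightarrow0\quad\text{as }g\to e,
\end{equation}
and for every $g\in G_1$,
\begin{equation}\label{rel}
\Pi_p\Pi_p^g\Pi_p\simeq m(g)\,\Pi_p,\qquad\Pi_p^g\Pi_p\Pi^g_p\simeq m(g)\,\Pi_p^g .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{hyp} and Proposition \ref{Q} (iv), (v), we have
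\[
\lim_p|\gamma\cdot Q_p^J-Q_p^J|_p^2=2\Vol(Y)\,(1-m(\gamma_1)).
\]
As $m(e)=1$, Lemma \ref{T} applies to $Q_p^J$. Its orthogonal projection $A_p$ on $\cA_p$ is self-adjoint, since $\cA_p$ is stable under adjoints.

Set $\chi(t)=\min(1,\max(0,t))$. On self-adjoint elements of $\HS_p$, the map $A\mapsto1_Y\chi(A)1_Y$ is equivariant and $1$-Lipschitz, and it fixes $Q_p^J$. Hence $\Pi_p=1_Y\chi(A_p)1_Y$ lies in $\cA_p$ and satisfies $\Pi_p\simeq Q_p^J\simeq A_p$. Lemma \ref{T} then gives \eqref{eps}.

For $g=\gamma_1$ we have $\Pi_p^g\simeq Q_p^{\gamma_*J}$, so \eqref{rel} follows from Proposition \ref{Q} (iii). The general case follows by density, since $m$ is continuous and $\limsup_p|\Pi^g_p-\Pi_p^{\gamma_1}|_p=\varepsilon(\gamma_1^{-1}g)$.
\end{proof}

\subsection{The quantum moment map}\label{momentsec}

Fix a simple factor of $G_1$. Its Lie algebra contains $\mathfrak{sl}_3(\R)$ or $\mathfrak{sp}_4(\R)$. It therefore contains a semidirect product $\mathfrak{sl}_2(\R)\ltimes V$, where $V$ is abelian and is an irreducible module of dimension $2$ or $3$, see \cite[\S\,1.6]{BHV08}. This gives a homomorphism $\widetilde{\SL}_2(\R)\ltimes V\to\widetilde G_1$, which we omit from the notation.

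The next proposition adapts the classical proof of relative property (T) for this semidirect product \cite[\S\,1.4]{BHV08}. The operator $\Pi_p$ need not be almost invariant under $\widetilde{\SL}_2(\R)$, and the parallel transport takes the place of this assumption.

\begin{prop}\label{tight}
For $v\in V$, set $\theta(v)=\limsup_p|\sigma_p(v)\Pi_p-\Pi_p|_p$. Then $\theta(v)\to0$ as $v\to0$.
\end{prop}

\begin{proof}
Let $E_p$ be the projection valued measure on $V^*$ with $\sigma_p(v)=\int e^{\sqrt{-1}\xi(v)}dE_p(\xi)$, and set
\[
\nu_p(B)=|E_p(B)\Pi_p|_p^2 .
\]
The total mass of $\nu_p$ tends to $\Vol(Y)$, and
\[
|\sigma_p(v)\Pi_p-\Pi_p|_p^2=\int|e^{\sqrt{-1}\xi(v)}-1|^2d\nu_p(\xi).
\]
Let $\overline{V^*}=V^*\cup\Sigma$ be the compactification of $V^*$ by its sphere at infinity $\Sigma$. It suffices to show that $\nu(\Sigma)=0$ for every weak limit $\nu$ of a subsequence of $\nu_p$ on $\overline{V^*}$. We fix such a subsequence.

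Let $g\in\widetilde{\SL}_2(\R)$. Since $\sigma_p(g)E_p(B)\sigma_p(g)^{-1}=E_p(gB)$, Lemma \ref{inner} gives $|E_p(B)\Pi_p^g|_p^2=g_*\nu_p(B)$. Consider the transport operator
\[
T_p=m(g)^{-1/2}\,\Pi_p^g\Pi_p\in\cA_p .
\]
Left and right multiplication by $E_p$ commute on $\HS_p$, so there is a measure $\kappa_p$ on $V^*\times V^*$ with
\[
\kappa_p(B\times B')=|E_p(B)\,T_p\,E_p(B')|_p^2 .
\]

We first identify its marginals. We have $\Pi_p^2\simeq\Pi_p$, and hence $(\Pi_p^g)^2\simeq\Pi_p^g$. Together with \eqref{rel}, this gives $T_p\simeq T_p\Pi_p$ and $T_p^*T_p\simeq\Pi_p$. The identity
\[
T_p^*T_p-\Pi_p^2=T_p^*(T_p-T_p\Pi_p)+(T_p^*T_p-\Pi_p)\Pi_p
\]
and the Cauchy--Schwarz inequality show that $T_p^*T_p-\Pi_p^2$ has trace norm $o(p^n)$. The same holds for $T_pT_p^*-(\Pi_p^g)^2$. Thus the marginals of $\kappa_p$ are $g_*\nu_p$ and $\nu_p$, up to errors tending to $0$ in total variation.

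Next we show that $\kappa_p$ stays at bounded distance from the diagonal. By Lemma \ref{inner},
\begin{equation}\label{char}
\int\big|e^{\sqrt{-1}(\xi-\xi')(v)}-1\big|^2d\kappa_p(\xi,\xi')=|v\cdot T_p-T_p|_p^2 .
\end{equation}
By \eqref{eps}, the upper limit in $p$ of the right hand side is at most
\[
m(g)^{-1}\big(\varepsilon(g^{-1}vg)+\varepsilon(v)\big)^2,
\]
which tends to $0$ with $v$. For each $t>0$, the average of the integrand over the ball $|v|\leq t$ is at least $1$ when $|\xi-\xi'|$ is large enough. Averaging \eqref{char}, using Fatou's lemma and letting $t\to0$, we get
\begin{equation}\label{near}
\lim_{R\to+\infty}\limsup_p\,\kappa_p\big(|\xi-\xi'|>R\big)=0 .
\end{equation}

Along a further subsequence, $\kappa_p$ converges to a measure $\kappa$ on $\overline{V^*}\times\overline{V^*}$ with marginals $g_*\nu$ and $\nu$. The closure of $\{|\xi-\xi'|\leq R\}$ lies in the union of $V^*\times V^*$ and the diagonal of $\Sigma\times\Sigma$. By \eqref{near}, this union carries $\kappa$. Hence $g_*\nu$ and $\nu$ agree on $\Sigma$.

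This holds for every $g$, so $\nu|_\Sigma$ projects to a finite $\SL_2(\R)$-invariant measure on $\mathbb P(V^*)$. As $V^*$ is irreducible, every orbit of an upper unipotent element converges to the highest weight line, and every orbit of a lower unipotent element converges to the lowest weight line. By Poincar\'e recurrence, the measure is carried by each of these two distinct points. Therefore $\nu(\Sigma)=0$.
\end{proof}

\subsection{Invariance of the complex structure}\label{rigidsec}

\begin{prop}\label{inv}
Every continuous vector of $L^2(Y)$ is $\Gamma$-invariant.
\end{prop}

\begin{proof}
Truncation preserves continuous vectors, so the bounded ones are dense among them. Let $f$ be a bounded continuous vector, extended by $0$ to $X$. Note that $\|g\cdot f\|_{L^\infty}=\|f\|_{L^\infty}$ for all $g\in G_1$.

If $\gamma_1\to g$, then $\gamma\cdot f\to g\cdot f$ boundedly and in measure, hence strongly as multiplication operators. By \eqref{equiv}, it follows that $\gamma\cdot(f\Pi_p)\to(g\cdot f)\Pi_p^g$ in $\HS_p$. Thus $f\Pi_p\in\cA_p$, and Lemma \ref{inner} gives the exact identity
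\[
\sigma_p(g)f\,\Pi_p=(g\cdot f)\,\sigma_p(g)\Pi_p .
\]
Take $g=v\in V$. Since $f\Pi_p\simeq\Pi_pf$, we get
\[
(v\cdot f-f)\,\Pi_p\simeq(v\cdot f)\big(\Pi_p-\sigma_p(v)\Pi_p\big)+\big(\sigma_p(v)\Pi_p-\Pi_p\big)f .
\]
By Proposition \ref{Q} (ii), this implies
\begin{equation}\label{unif}
\|v\cdot f-f\|_{L^2}\leq2\,\theta(v)\,\|f\|_{L^\infty}.
\end{equation}

The function $\theta$ does not depend on $f$. We may thus apply \eqref{unif} to $a\cdot f$ and $ava^{-1}$ for any $a\in\widetilde{\SL}_2(\R)$, which gives
\[
\|v\cdot f-f\|_{L^2}\leq2\,\theta(ava^{-1})\,\|f\|_{L^\infty}.
\]
If $v$ lies on the highest weight line of $V$, then $ava^{-1}$ can be made arbitrarily small. Proposition \ref{tight} then shows that $v\cdot f=f$.

The kernel of the representation of $G_1$ on the continuous vectors of $L^2(Y)$ is therefore a closed normal subgroup containing a nontrivial one-parameter subgroup of each simple factor. Hence it is all of $G_1$.
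\end{proof}

\begin{theorem}\label{rigid}
Under the assumption \eqref{hyp}, we have $m\equiv1$. In other words, $J$ is $\Gamma$-invariant.
\end{theorem}

\begin{proof}
The diagonal action of $\Gamma$ on $(X\times X,\om\oplus\om)$ is quantizable for $L\boxtimes L$. The measurable complex structure $J\oplus J$ over $Y\times Y$ satisfies \eqref{hyp} with the function $m^2$. By Proposition \ref{inv} applied to this action, every continuous vector of $L^2(Y\times Y)$ is invariant.

Let $\Pi_p$ be the operators of Proposition \ref{Pi} for the action on $X$. By \eqref{lip} and \eqref{equiv}, the function $\kk(\Pi_p)$ is a continuous vector of $L^2(Y\times Y)$. Hence $\kk(\gamma\cdot\Pi_p)=\kk(\Pi_p)$ for all $\gamma$ and $p$. Since $\Pi_p\simeq Q_p^J$ and $\gamma\cdot\Pi_p\simeq Q_p^{\gamma_*J}$, Proposition \ref{Q} (iv) gives $m(\gamma_1)=1$. We conclude by density.
\end{proof}

\section{Applications}\label{applisec}

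We return to the groups $\Gamma\subset G$ of the introduction, which have property (T). We prove Theorem \ref{main} in Section \ref{cocsec}, Theorem \ref{bound} in Section \ref{finsec} and Theorem \ref{arith} in Section \ref{arithsec}. We use two consequences of the superrigidity theory of Margulis \cite[Ch.\,VIII--IX]{Mar91}:
\begin{enumerate}
\item[(M1)] $H^1(\Gamma,W)=0$ for every finite dimensional real representation $W$.
\item[(M2)] If $\Gamma$ is not cocompact, its finite dimensional unitary representations have finite image.
\end{enumerate}

\subsection{The derivative cocycle}\label{cocsec}

We first make \eqref{super} precise. In the form given by Fisher and Margulis in \cite[Th.\,1.4]{FM03}, cocycle superrigidity reads as follows. Consider a measurable cocycle with values in $\Sp_{2n}(\R)$ over an ergodic probability preserving action of $\Gamma$, such that the logarithm of its norm is integrable for each $\gamma$. Then it is cohomologous to $\rho(\gamma)c(\gamma,x)$, where $\rho:G\to\Sp_{2n}(\R)$ is a continuous homomorphism and $c$ takes values in a compact subgroup $C$ commuting with $\rho(G)$.

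We apply this to the derivative cocycle in a bounded measurable symplectic framing. Taking $C$ maximal, there are countably many pairs $(\rho,C)$ up to conjugation. The framings over the ergodic components can be chosen measurably by \cite{FMW04}, and grouping the components according to $(\rho,C)$ gives the sets $Y$ of \eqref{super}.

\begin{lem}\label{lift}
Let $\Gamma$ act symplectically on a compact rational symplectic manifold. After rescaling $\om$, there is a line bundle satisfying \eqref{preq} for which every element of $\Gamma$ is quantizable.
\end{lem}

\begin{proof}
Rescale $\om$ and choose $L$ satisfying \eqref{preq}. The isomorphism classes of flat Hermitian line bundles form the compact abelian Lie group $A=H^1(X,U(1))$, and $b(\gamma)=\gamma_*L\otimes L^{-1}$ is a cocycle with values in $A$.

As $\Gamma$ is finitely generated, the cocycles form a compact Lie group $Z^1(\Gamma,A)$, with Lie algebra $Z^1(\Gamma,H^1(X,\R))$. By (M1), its identity component consists of coboundaries, so $H^1(\Gamma,A)$ is finite. Hence there are $k\geq1$ and $F\in A$ with $b(\gamma)^k=\gamma_*F\otimes F^{-1}$ for all $\gamma$. The bundle $L^k\otimes F^{-1}$ satisfies \eqref{preq} for $k\om$, and its isomorphism class is invariant.
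\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lift}, we may assume that the action is quantizable. Write $\rho=\rho_Y$. Let $G_2$ be the product of the factors on which $\rho$ is trivial, and $G_1$ the product of the others. Suppose that both are nontrivial.

A continuous homomorphism from a non-archimedean factor to a Lie group has open kernel, and is therefore trivial. Thus $G_1$ is a connected semisimple Lie group whose simple factors have real rank at least $2$. The group $G_2$ has property (T), and $\Gamma$ projects densely to $G_1$ by irreducibility. We are in the setting of Section \ref{quantsec}.

Choose a compatible complex structure $J_0$ on $\R^{2n}$ preserved by the compact group $C$. Let $J$ be the measurable complex structure over $Y$ which equals $J_0$ in the framing of \eqref{super}. In this framing, $\gamma_*J=\rho(\gamma_1)J_0\rho(\gamma_1)^{-1}$. Hence \eqref{hyp} holds with
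\[
m(g)=m\big(J_0,\rho(g)J_0\rho(g)^{-1}\big).
\]
By Theorem \ref{rigid}, the group $\rho(G_1)$ preserves $J_0$, so it lies in a compact group. As $G_1$ has no compact factor, $\rho$ is trivial on $G_1$. This is a contradiction.
\end{proof}

\subsection{Actions preserving a measurable metric}\label{finsec}

It remains to pass from an invariant measurable metric to finiteness. We claim no novelty for this step, which is the subject of \cite{Pre26}, but we give a direct proof so that our results do not depend on that preprint. It combines the idea of Zimmer's discrete spectrum theorem \cite{Zim91} with the classical doubling argument against small subgroups.

\begin{prop}\label{finite}
Let $\Gamma$ be a countable group with property (T) whose finite dimensional unitary representations have finite image. If an action of $\Gamma$ on $X$ preserves $dv$ and a measurable Riemannian metric, then it has finite image.
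\end{prop}

\begin{proof}
Let $\mathcal F$ be the bundle of all frames $u:\R^{2n}\to T_xX$. The orthonormal frames of the measurable metric carry an invariant probability measure. We can thus fix an ergodic invariant probability measure $\lambda$ on $\mathcal F$.

\emph{Step 1: the local model.} The affine group of $\R^{2n}$ acts unitarily on $L^2(\R^{2n})$ by $a\phi=|\det a|^{-1/2}\phi\circ a^{-1}$. Choose a real function $\phi_0\in C_c^\infty(\R^{2n})$ with trivial stabilizer. Let $\phi_1,\dots,\phi_N$ be its derivatives along a basis of the Lie algebra, which are linearly independent, and set $\phi=(\phi_0,\dots,\phi_N)$. For two tuples of functions, let $\Gr(\psi,\psi')$ be the matrix of the products $\langle\psi_i,\psi'_j\rangle$.

The map $a\mapsto\Gr(\phi,a\phi)$ is an immersion at the identity. Also $\langle a\phi_0,\phi_0\rangle\to0$ as $a\to\infty$, so $\|a\phi-\phi\|$ is small only for $a$ near the identity. Near the identity, $a^2\phi-\phi=2(a\phi-\phi)+O(\|a\phi-\phi\|^2)$. We can therefore fix $0<\delta<\|\phi\|/2$ with the following property: if $\|a\phi-\phi\|\leq2\delta$ and $\Gr(\phi,b\phi)=\Gr(\phi,a\phi)$, then
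\begin{equation}\label{double}
b=a\qquad\text{and}\qquad\|a^2\phi-\phi\|\geq\tfrac32\|a\phi-\phi\| .
\end{equation}

\emph{Step 2: equivariant states.} For a frame $u$ at $x$ and $r>0$, define $S_r(u)\in L^2(X)^{N+1}$ by
\[
S_r(u)\big(\exp_x(ruZ)\big)=|\det(ru)|^{-1/2}\phi(Z)
\]
on a geodesic ball of fixed small radius, and by $0$ elsewhere. These vectors are uniformly bounded and continuous in $r$. Differentiability gives $\|\gamma\cdot S_r(u)-S_r(\gamma u)\|\to0$ as $r\to0$, for all $\gamma$ and $u$.

Let $\Psi_r$ be the orthogonal projection of $S_r$ on the equivariant maps in $L^2(\mathcal F,\lambda;L^2(X)^{N+1})$. It is continuous in $r$. By dominated convergence and property (T), we have $\|\Psi_r-S_r\|_{L^2(\lambda)}\to0$ as $r\to0$. For a normal subgroup $\Gamma'$ of finite index, set
\[
\Delta(r,\Gamma')=\sup_{\gamma\in\Gamma'}\|\Psi_r\circ\gamma-\Psi_r\|_{L^2(\lambda)},
\]
which is again continuous in $r$.

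The map $\Psi_r$ defines an equivariant Hilbert--Schmidt operator, so it is a limit of equivariant maps with values in finite dimensional subrepresentations. These subrepresentations have finite image, and hence
\begin{equation}\label{small}
\inf_{\Gamma'}\Delta(r,\Gamma')=0\quad\text{for each }r>0 .
\end{equation}
Let $\overline\Psi_r$ be the conditional expectation of $\Psi_r$ with respect to the $\Gamma'$-invariant sets. It is equivariant, so $\|\Psi_r(u)-\overline\Psi_r(u)\|$ is constant by ergodicity. This constant is at most $\Delta(r,\Gamma')$, because $\overline\Psi_r$ lies in the closed convex hull of the maps $\Psi_r\circ\gamma$ with $\gamma\in\Gamma'$. Thus for $\gamma\in\Gamma'$ and almost every $u$,
\begin{equation}\label{point}
\|\Psi_r(\gamma u)-\Psi_r(u)\|\leq2\Delta(r,\Gamma').
\end{equation}

\emph{Step 3: doubling.} We show that some $\Gamma'$ fixes the base point of $\lambda$-almost every frame. Suppose not. If $u$ and $\gamma u$ have different base points, then $S_r(u)$ and $S_r(\gamma u)$ are orthogonal for small $r$. By \eqref{point}, it follows that for every $\Gamma'$,
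\[
\liminf_{r\to0}\Delta(r,\Gamma')\geq\|\phi\|/\sqrt2>\delta .
\]
By \eqref{small} and continuity, there are $r_j\to0$ and subgroups $\Gamma_j$ with $\Delta(r_j,\Gamma_j)=\delta$. Write $\Psi^j=\Psi_{r_j}$, choose $\gamma_j\in\Gamma_j$ with $\|\Psi^j\circ\gamma_j-\Psi^j\|_{L^2(\lambda)}\to\delta$, and set
\[
D_j(u)=\|\Psi^j(\gamma_j^2u)-\Psi^j(u)\|-\tfrac32\|\Psi^j(\gamma_ju)-\Psi^j(u)\| .
\]

We claim that $\lambda(D_j<-\eta)\to0$ for every $\eta>0$. Otherwise, pass to a subsequence along which these measures are bounded below. Since $\lambda$ is invariant, we can choose frames $u_j$ with $D_j(u_j)<-\eta$ such that $u_j$, $\gamma_ju_j$ and $\gamma_j^2u_j$ stay in a compact subset of $\mathcal F$. We can also require that at these three frames, $\Psi^j-S_{r_j}$ tends to $0$, and both equivariance and \eqref{point} hold.

As $2\delta<\sqrt2\|\phi\|$, the supports of $S_{r_j}$ at two consecutive frames must then meet for large $j$. So the three base points are within distance $O(r_j)$ of each other. In the rescaled charts $Z\mapsto\exp(r_ju_jZ)$, the three values of $\Psi^j$ converge along a subsequence to $\phi$, $a\phi$ and $ab\phi$, for some affine maps $a$ and $b$. We have $\|a\phi-\phi\|\leq2\delta$, and equivariance gives
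\[
\Gr(\phi,a\phi)=\Gr(a\phi,ab\phi)=\Gr(\phi,b\phi).
\]
Then \eqref{double} contradicts $D_j(u_j)<-\eta$, and the claim follows.

The functions $D_j$ are uniformly bounded by \eqref{point}. The claim thus gives
\[
\liminf_j\|\Psi^j\circ\gamma_j^2-\Psi^j\|_{L^2(\lambda)}\geq\tfrac32\delta,
\]
which contradicts $\Delta(r_j,\Gamma_j)=\delta$.

\emph{Step 4: conclusion.} Disintegrating $\lambda$ over $X$, we find a point $x$ fixed by a subgroup $\Gamma'$ of finite index, and a $\Gamma'$-invariant probability measure on the frames at $x$. The representation of $\Gamma'$ on $T_xX$ is then bounded, hence orthogonal. By inducing it to $\Gamma$, we see that it has finite image. Its kernel $\Gamma''$ has property (T), so it is finitely generated and has no nonzero homomorphism to $\R$.

Thurston's stability theorem \cite{Thu74} states that a $C^1$ action of such a group on a connected manifold is trivial if it fixes a point with trivial derivative. Hence $\Gamma''$ acts trivially.
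\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
As $\dim X<s(G)$, Theorem \ref{main} shows that every $\rho_Y$ is trivial. By \eqref{super}, a scalar product on $\R^{2n}$ preserved by the values of $c$ then defines an invariant measurable metric over $Y$. This gives the first claim. The second follows from (M2) and Proposition \ref{finite}.
\end{proof}

\subsection{Special linear and symplectic groups}\label{arithsec}

\begin{proof}[Proof of Theorem \ref{arith}]
Let $\mathbf G$ be $\SL_d$ or $\Sp_{2d}$. Then $\Gamma$ is a non-cocompact lattice in $G=\prod_{w\in S}\mathbf G(K_w)$, and it is irreducible by strong approximation. If $S$ contains a finite place, then $s(G)=+\infty$, and the first statement follows from Theorem \ref{bound}.

Suppose now that all places of $S$ are archimedean, and set $r=[K:\Q]$. Let $\Omega$ be the standard alternating form on $K^{2d}$. The group $\Sp_{2d}(\mathcal O_K)$ acts faithfully on the torus
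\[
(K\otimes_\Q\R)^{2d}/\mathcal O_K^{2d},
\]
preserving the integral symplectic form $\Tr_{K/\Q}\circ\,\Omega$. It contains $\SL_d(\mathcal O_K)$ through $g\mapsto\mathrm{diag}(g,{}^tg^{-1})$. In both cases, we get a faithful action of $\Gamma$ in dimension $2dr$.

By Theorem \ref{bound}, it remains to show that $s(G)\geq2dr$. A symplectic representation of $G$ which is nontrivial on every factor complexifies to a faithful symplectic representation of $\mathfrak g^{\oplus r}$, where $\mathfrak g$ is $\mathfrak{sl}_d(\C)$ or $\mathfrak{sp}_{2d}(\C)$. This representation is an orthogonal sum of blocks, each of which is either an irreducible symplectic representation $W$, or a sum $W\oplus W^*$ with $W$ irreducible. Every copy of $\mathfrak g$ acts nontrivially on some block. It thus suffices to show that a block on which exactly $j\geq1$ copies act nontrivially has dimension at least $2dj$. For such a block, $W$ is a tensor product of $j$ nontrivial irreducible representations of $\mathfrak g$.

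For $\mathfrak{sp}_{2d}(\C)$, this gives $\dim W\geq(2d)^j\geq2dj$. For $\mathfrak{sl}_d(\C)$, it gives $\dim(W\oplus W^*)\geq2d^j\geq2dj$, which settles blocks of the second type.

In the remaining case, $W$ is symplectic, and hence so is one of its tensor factors. For $d\geq3$, the nontrivial irreducible representations of $\mathfrak{sl}_d(\C)$ of dimension less than $2d$ are $\C^d$, its dual, and $\Lambda^2\C^4$ when $d=4$. The first two are not self-dual, and the third is orthogonal. The symplectic tensor factor therefore has dimension at least $2d$, so that $\dim W\geq2d\cdot d^{j-1}\geq2dj$.
\end{proof}

\end{document}
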